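\documentclass{amsart}

\usepackage{amsmath,amssymb,amsthm}
\usepackage{hyperref}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\nc}[1]{\langle\!\langle #1\rangle\!\rangle}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{ques}[thm]{Question}

\theoremstyle{definition}
\newtheorem{defi}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}

\numberwithin{equation}{section}

\begin{document}

\title{Knotted tori that share an exterior}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
A knot in $S^3$ is determined by its exterior, and at most two knotted spheres in $S^4$ have the same exterior. We show that nothing of this kind holds for tori: there are infinitely many pairwise inequivalent smooth tori in $S^4$ with diffeomorphic exteriors, and for every $k$ there is an exterior shared by exactly $k$ tori. We also construct infinitely many Klein bottles with a common exterior. This completes the list of closed surfaces in $S^4$ that are determined by their exteriors up to finite ambiguity.
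\end{abstract}

\keywords{Knot complement problem, surface knots, torus surgery, peripheral subgroups}
\subjclass[2020]{57K45; 57K40, 57R65, 20E06}

\maketitle

The knot complement problem asks how much is lost in passing from a knot to its exterior. For knots in $S^3$ nothing is lost, by the theorem of Gordon and Luecke~\cite{GL}. In this paper we study the problem for \emph{surface knots}, that is, for closed connected surfaces in $S^4$.

\vspace{5pt}
For most surfaces very little is lost. Gluck showed that at most two knotted spheres have a given exterior~\cite{Gluck}, and two can occur~\cite{CS,Gordon}. Price proved the same upper bound for projective planes~\cite{Price}. A surface of negative Euler characteristic is determined by its exterior, because the boundary of the exterior is a circle bundle in only one way. The same holds for a Klein bottle with non-zero normal Euler number.

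\vspace{5pt}
This leaves tori, and Klein bottles with normal Euler number zero. Here the boundary is a circle bundle in infinitely many ways, so the exterior has infinitely many fillings, just as for a classical knot. Non-trivial surgeries on tori which give back $S^4$ are known~\cite{Montesinos,Iwase,Larson,Kuhrman}. But to our knowledge it has been open whether a torus is determined by its exterior, even up to finite ambiguity. Our main result shows that every conceivable ambiguity occurs.

\begin{thm}\label{thm:tori}
For every $k\in\{1,2,3,\ldots,\infty\}$ there is a compact $4$-manifold $E_k$ which is the exterior of exactly $k$ tori in $S^4$, up to equivalence. No two of these $k$ tori are related by a homeomorphism of $S^4$.
\end{thm}

The examples are explicit. Let $\mu,\lambda$ generate $\pi_1(T^2\times D^2)$, and take the connected sum with five copies of $S^1\times S^3$, with generators $x,y,h,a,b$. Then $E_\infty$ is obtained by surgery on six circles, which impose the relations
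\begin{equation}\label{eq:example}
\begin{aligned}
\mu x\mu^{-1}&=x^2, &\qquad yhy&=hyh, &\qquad a&=h[\mu,y]h^{-1},\\
y^2&=\lambda, & aba&=bab, & b^4&=y.
\end{aligned}
\end{equation}
Each curve $\mu\lambda^j$ is the meridian of a torus in $S^4$ with exterior $E_\infty$, and for $j\geq0$ these tori are pairwise distinct.

The strategy resembles Kegel and Piccirillo's construction of knots in $S^3$ with four common surgeries~\cite{KP}. They start from the Hopf link, whose $(0,n)$-surgery is $S^3$ for every $n$. They then entangle it with an additional surgery curve, in such a way that for each of several fillings a different sequence of slides and cancellations becomes available, while none is available before filling. We work one dimension higher, where the same line of fillings of the Hopf link appears. In dimension four homotopic circles are isotopic. So whether our additional curves can be cancelled is a question about the fundamental group, and we can arrange that the answer is yes for infinitely many fillings at once.

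The method also applies in the one remaining case.

\begin{thm}\label{thm:klein}
There are infinitely many Klein bottles in $S^4$ with diffeomorphic exteriors, no two of which are related by a homeomorphism of $S^4$.
\end{thm}

\begin{cor}\label{cor:list}
Fix a closed connected surface and a normal Euler number with which it embeds in $S^4$. Surface knots of this type are determined by their exteriors up to finite ambiguity if and only if the Euler characteristic and the normal Euler number are not both zero.
\end{cor}

The closest earlier results that we know concern disks. Suciu found infinitely many ribbon $n$-disks with the same exterior for $n\geq3$~\cite{Suciu}, and Abe and Tange did so for $n=2$~\cite{AT}. Like Suciu, we tell our examples apart by the position of the meridian in a fixed group. For this we need large peripheral subgroups. Surface knots with non-cyclic peripheral subgroups appear for example in~\cite{Litherland,KK,HKMN}. Three further ingredients are borrowed. Recognizing $S^4$ by moves on a presentation goes back to Andrews and Curtis~\cite{AC}. Groups that either collapse or contain a given group, according to whether a test word is trivial, go back to the Adian--Rabin theorem~\cite{Rabin}. The test word we use for Klein bottles is due to Baumslag and Solitar~\cite{BS}.

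\subsection*{Outline}
In Section~\ref{sec:construction} we build the manifolds $E_k$ and show that many of their fillings are $S^4$. In Section~\ref{sec:distinguish} we distinguish and count the resulting tori. Theorem~\ref{thm:klein} and Corollary~\ref{cor:list} are proved in Section~\ref{sec:klein}, and Section~\ref{sec:questions} lists some questions. The computations with amalgamated products are collected in Appendix~\ref{app}.

\subsection*{Conventions}
Manifolds and embeddings are smooth, and $S^4$ carries its standard smooth structure. The exterior $E(F)$ of a surface knot $F$ is the complement of an open tubular neighborhood. Two surface knots are \emph{equivalent} if some diffeomorphism of $S^4$ takes one to the other; no condition is placed on orientations. We write $[g,g']=gg'g^{-1}g'^{-1}$, and $\nc{g}$ for the normal closure of $g$. A relation $u=v$ stands for the word $uv^{-1}$.

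\section{Constructing tori that share an exterior}\label{sec:construction}

All of our manifolds are made by surgery on circles, that is, by replacing $S^1\times D^3$ with $D^2\times S^2$. A circle in an orientable $4$-manifold has two framings, and so there are two ways to do this.

\begin{defi}
Let $X$ be a compact connected oriented $4$-manifold. Identify the fundamental group of $X\,\#\,p(S^1\times S^3)$ with $\pi_1(X)*\langle x_1,\ldots,x_p\rangle$, and let $w_1,\ldots,w_q$ be elements of this group. We write
\[
X\langle x_1,\ldots,x_p\mid w_1,\ldots,w_q\rangle
\]
for any manifold obtained by surgery, with any framings, on disjoint circles in the interior which represent the $w_i$.
\end{defi}

Homotopic links of circles in a $4$-manifold are isotopic, so the result depends only on the words and the framings. Its boundary is $\partial X$, and its fundamental group is obtained from $\pi_1(X)$ by adding the generators $x_i$ and the relators $w_i$. Since everything happens in the interior, the operation commutes with gluing something to $\partial X$. The next lemma is analogous to the Kirby moves in~\cite{KP}.

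\begin{lem}\label{lem:moves}
Surgery on $S^1\times\{\mathrm{pt}\}\subset S^1\times S^3$ gives $S^4$ for both framings. Moreover, the following moves preserve the diffeomorphism type of $X\langle x_1,\ldots,x_p\mid w_1,\ldots,w_q\rangle$, for a suitable choice of the new framings.
\begin{enumerate}
\item \emph{Slide:} replace $w_i$ by a word which is equal to it modulo the other relators.
\item \emph{Cancel:} if $w_i=x_l^{\pm1}$, delete $w_i$ and $x_l$, and set $x_l=1$ in the other relators.
\end{enumerate}
\end{lem}

\begin{proof}
The product framing gives $S^1\times D^3\cup D^2\times S^2=S^4$. The two framings are exchanged by the diffeomorphism of $S^1\times S^3$ which rotates $S^3$ once, fixing the point, as one goes around $S^1$.

For a slide, first surger all the other circles. In the resulting manifold the old and the new circle are homotopic, hence isotopic, and we carry the framing along the isotopy.

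For a cancellation, first use slides to remove $x_l$ from the other relators. Their circles may then be taken to miss the $l$th summand $S^1\times S^3$, and the circle for $w_i$ may be taken to be $S^1\times\{\mathrm{pt}\}$ in that summand. Surgery turns this summand into $S^4$.
\end{proof}

We now describe a configuration of circles which acts as a surgery on a curve $\gamma$, provided that a second curve $\eta$ is null-homotopic.

\begin{defi}\label{def:conditional}
For $\gamma,\eta\in\pi_1(X)$, a \emph{conditional surgery on $\gamma$ with test curve $\eta$} is a manifold
\[
X_{\gamma,\eta}=X\langle h,a,b\mid \gamma h\gamma=h\gamma h,\ aba=bab,\ a=h\eta h^{-1},\ b^4=\gamma\rangle .
\]
\end{defi}

\begin{lem}\label{lem:collapse}
If $\eta=1$ in $\pi_1(X)$, then $X_{\gamma,\eta}$ is diffeomorphic to a surgery on $\gamma$ in $X$.
\end{lem}

\begin{proof}
The third relator is $a$, so we cancel it. The second relator becomes $b^{-1}$, and we cancel that too. The fourth relator is now $\gamma^{-1}$. Modulo $\gamma$ the first relator equals $h^{-1}$, so after a slide it cancels as well. Only $\gamma^{-1}$ remains.
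\end{proof}

On the other hand, we will see in Lemma~\ref{lem:embed} that if $\gamma$ and $\eta$ satisfy no relation $\gamma^p\eta^q=1$ with $(p,q)\neq(0,0)$, then a conditional surgery kills nothing in $\pi_1(X)$.

\vspace{5pt}
Next we set up the fillings. Let $\mu,\lambda$ be the standard generators of $\pi_1(T^2)$, and put
\[
m_j=\mu\lambda^j\qquad(j\in\Z).
\]
If $T^2\times I$ is viewed as the exterior of the Hopf link, then filling one side along $\lambda$ and the other along $m_j$ is the $(0,j)$-surgery. We will keep the second filling, and replace the first by a conditional surgery.

Let $V_j$ be the solid torus with boundary $T^2$ in which $m_j$ bounds a disk. For a $4$-manifold $Y$ with boundary $T^2\times S^1$ we define
\[
Y(j)=Y\cup (V_j\times S^1).
\]
Then $\pi_1(Y(j))=\pi_1(Y)/\nc{m_j}$. The product of the core of $V_j$ with $S^1$ is a torus $T_j\subset Y(j)$ with exterior $Y$ and meridian $m_j$. For example,
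\begin{equation}\label{eq:base}
(T^2\times D^2)(j)=\partial(V_j\times D^2)\cong S^1\times S^3,
\end{equation}
where $\lambda$ generates the fundamental group and $\mu=\lambda^{-j}$.

Now fix a manifold
\[
W=(T^2\times D^2)\langle x,y\mid \mu x\mu^{-1}=x^2,\ y^2=\lambda\rangle,
\]
and define test curves in $W$ by
\[
\eta_\infty=[\mu,y],\qquad \eta_1=[x,\lambda],\qquad \eta_{i+1}=[\eta_i,m_i]\quad(i\geq1).
\]
For $k\in\{1,2,\ldots,\infty\}$ we fix any framings and set
\[
E_k=W_{y,\eta_k}.
\]
For $k=\infty$ this is the manifold described by~\eqref{eq:example}. Let $J_\infty=\Z$, and let $J_k=\{0,1,\ldots,k-1\}$ for finite $k$.

\begin{thm}\label{thm:fillings}
For every $j\in J_k$ the filling $E_k(j)$ is diffeomorphic to $S^4$. Thus the $T_j$ with $j\in J_k$ are tori in $S^4$ with exterior $E_k$.
\end{thm}

\begin{proof}
We first check that $\eta_k=1$ in $\pi_1(W(j))$. In this group $\mu=\lambda^{-j}=y^{-2j}$ commutes with $y$, which settles the case $k=\infty$. Let $k$ be finite. If $j=0$ then $\mu=1$, so $x=x^2$ and hence $\eta_1=1$. If $1\leq j\leq k-1$ then $\eta_{j+1}=[\eta_j,m_j]=1$. In both cases it follows that $\eta_k=1$.

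Since $E_k(j)=W(j)_{y,\eta_k}$, Lemma~\ref{lem:collapse} shows that $E_k(j)$ is a surgery on $y$ in $W(j)$. By~\eqref{eq:base} this is a manifold
\[
(S^1\times S^3)\langle x,y\mid \lambda^{-j}x\lambda^{j}x^{-2},\ y^2\lambda^{-1},\ y\rangle .
\]
We cancel $y$, and the second relator becomes $\lambda^{-1}$. Modulo $\lambda$ the first relator equals $x^{-1}$, so we slide and cancel $x$. What is left is a surgery on $\lambda$ in $S^1\times S^3$, which is $S^4$.
\end{proof}

\begin{rem}
The two extra generators of $W$ have different jobs. The square root $y$ of $\lambda$ supplies a non-trivial test curve which dies in every filling. The generator $x$ marks the slope $\mu$, and this will prevent a symmetry of $E_k$ from shifting the slopes $m_j$.
\end{rem}

\section{Distinguishing tori that share an exterior}\label{sec:distinguish}

Fix $k$ and write $G=\pi_1(E_k)$. The test curve $\eta_k$ is a commutator, so the relations show that $a,b,y,h,\lambda$ and $x$ are null-homologous. Hence $H_1(E_k)\cong\Z$, generated by $\mu$. Everything else that we need to know about $G$ is contained in the following theorem, whose proof is given in Appendix~\ref{app}.

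\begin{thm}\label{thm:groups}\hfill
\begin{enumerate}
\item The elements $\mu$ and $\lambda$ generate a subgroup $P\cong\Z^2$ of $G$.
\item The group $G/\nc{m_j^3}$ contains an element of order $7$ if and only if $j=0$.
\item If $j\notin J_k$, then $G/\nc{m_j}$ is non-trivial.
\end{enumerate}
\end{thm}

Recall that the \emph{peripheral subgroup} of a surface knot $F$ is the image of $\pi_1(\partial E(F))$ in $\pi_1(E(F))$. The next lemma is standard.

\begin{lem}\label{lem:peripheral}
Let $F,F'$ be tori or Klein bottles in $S^4$. A homeomorphism $(S^4,F)\to(S^4,F')$ induces an isomorphism $\pi_1(E(F))\to\pi_1(E(F'))$ which takes the peripheral subgroup onto the peripheral subgroup, and the meridian to the meridian or its inverse.
\end{lem}

\begin{proof}
Shrinking tubular neighborhoods $\nu F$ form a neighborhood basis of $F$, and the inclusions between the sets $\nu F\setminus F$ are homotopy equivalences. Interlacing these neighborhoods with the preimages of those of $F'$ gives an isomorphism $\pi_1(\partial E(F))\to\pi_1(\partial E(F'))$. It is compatible with the maps to the fundamental groups of the complements and of the surfaces. The meridian generates the kernel of $\pi_1(\partial E(F))\to\pi_1(F)$, which is infinite cyclic.
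\end{proof}

\begin{thm}\label{thm:distinguish}
Let $i,j\in J_k$. If $(S^4,T_i)$ and $(S^4,T_j)$ are homeomorphic, then $j=\pm i$.
\end{thm}

\begin{proof}
The circle $s=\{\mathrm{pt}\}\times\partial D^2$ is null-homotopic in $E_k$, so both tori have peripheral subgroup $P$. Lemma~\ref{lem:peripheral} gives an automorphism $\Phi$ of $G$ with $\Phi(P)=P$ and $\Phi(m_i)=m_j^{\pm1}$. Since $P\cong\Z^2$ and $P\cap[G,G]=\langle\lambda\rangle$, we have
\[
\Phi(\lambda)=\lambda^{\pm1}\quad\text{and}\quad\Phi(\mu)=m_c^{\pm1}\quad\text{for some }c\in\Z .
\]
So $G/\nc{m_0^3}\cong G/\nc{m_c^3}$, and Theorem~\ref{thm:groups}(2) forces $c=0$. Therefore $\Phi(m_i)=\mu^{\pm1}\lambda^{\pm i}$, and $j=\pm i$.
\end{proof}

At this point we have infinitely many tori with exterior $E_\infty$. To get the exact count for finite $k$, we must also deal with meridians that involve $s$.

\begin{lem}\label{lem:twist}
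There is a diffeomorphism of $E_k$ which acts on $H_1(\partial E_k)$ by $\mu\mapsto\mu+s$ and fixes $\lambda$ and $s$.
\end{lem}

\begin{proof}
Use coordinates $(\theta,\varphi,v)$ on $T^2\times D^2$, where $\theta\in[0,2\pi]$ runs along $\mu$. Let $\rho(\theta,\varphi,v)=(\theta,\varphi,e^{if(\theta)}v)$, where $f=0$ near $0$ and $f=2\pi$ near $2\pi$. This map acts on the boundary as required.

The manifold $E_k$ is obtained from $Z=(T^2\times D^2)\,\#\,5(S^1\times S^3)$ by surgery on a framed link $L$ of six circles. We form the connected sums near $\theta=0$, where $\rho$ is the identity. Then $\rho$ extends to $Z$ and acts trivially on $\pi_1(Z)$. Hence $\rho(L)$ is isotopic to $L$, and after an isotopy supported in the interior, $\rho$ fixes $L$ pointwise.

It remains to see that $\rho$ preserves the framings. Choose a spin structure $\sigma$ on $Z$. It extends over the surgery for exactly one of the two framings of a given circle. So $\rho$ preserves the framing of a component of $L$ exactly when the class $\delta=\rho^*\sigma-\sigma\in H^1(Z;\Z/2)$ vanishes on that component. The classes $\lambda,x,y,h,a,b$ are represented by loops near which the original $\rho$ is the identity, so $\delta$ vanishes on them. Since $\mu$ has exponent sum zero in all six relators, $\delta$ vanishes on every component of $L$. Thus $\rho$ extends over the surgeries.
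\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:tori}]
By Theorems~\ref{thm:fillings} and~\ref{thm:distinguish}, the $T_j$ with $0\leq j<k$ are $k$ tori in $S^4$ with exterior $E_k$, and no two of them are related by a homeomorphism.

Conversely, let $T\subset S^4$ be a torus whose exterior is identified with $E_k$. Its meridian generates $H_1(E_k)$, so up to sign it has class $\mu+j\lambda+cs$ in $H_1(\partial E_k)$. By Lemma~\ref{lem:twist} we may change the identification so that $c=0$. Then $G/\nc{m_j}=\pi_1(S^4)$ is trivial, so $j\in J_k$ by Theorem~\ref{thm:groups}(3). Every diffeomorphism of $T^3=\partial(T^2\times D^2)$ is isotopic to a linear one~\cite{Waldhausen}. A linear one which preserves the meridian up to sign extends over the pair $(T^2\times D^2,T^2\times\{0\})$. Hence $T$ is equivalent to $T_j$, which finishes the proof for finite $k$.

For $k=\infty$ this shows that there are countably many tori with exterior $E_\infty$, and the $T_j$ with $j\geq0$ form the required infinite family.
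\end{proof}

\begin{rem}\hfill
\begin{enumerate}
\item For $k=\infty$ the last sentence of Theorem~\ref{thm:tori} refers to the family $T_0,T_1,T_2,\ldots$; we do not compare $T_j$ with $T_{-j}$.
\item The proofs of Theorems~\ref{thm:fillings} and~\ref{thm:distinguish} work unchanged with $T^2\times D^n$ in place of $T^2\times D^2$. So for every $n\geq2$ there are infinitely many inequivalent copies of $S^1\times S^{n-1}$ in $S^{n+2}$ with diffeomorphic exteriors.
\end{enumerate}
\end{rem}

\section{Klein bottles that share an exterior}\label{sec:klein}

The proof of Theorem~\ref{thm:klein} again uses a conditional surgery, but we need a different supply of $4$-spheres. It comes from twist spinning.

Let $V=S^1\times D^2\subset\C^2$, and let $\iota(u,v)=(\bar u,\bar v)$. The mapping torus $N$ of $\iota$ is an orientable $4$-manifold. It is a disk bundle over a Klein bottle, namely the mapping torus of the core of $V$. We have
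\[
\pi_1(N)=\langle t,z\mid ztz^{-1}=t^{-1}\rangle,
\]
where $t$ generates $\pi_1(V)$ and $z$ is the circle swept out by the fixed point $(1,1)$.

For odd $n\geq1$, glue a second copy of $V$ to $V$ by a linear map of the boundary, so that its meridian represents $t^n$. This gives a lens space $L_n$ with $\pi_1(L_n)\cong\Z/n$. On the boundary $\iota$ acts as $-\mathrm{id}$, which commutes with the gluing map. So $\iota$ extends to an involution of $L_n$, whose mapping torus is $N\cup N$. For any $4$-manifold $Y$ with boundary $\partial N$, we write $Y[n]$ for the result of attaching the second copy of $N$ in this way. Then $Y[n]$ contains a Klein bottle $K_n$ with exterior $Y$.

\begin{lem}\label{lem:twistspin}
For odd $n$, surgery on $z$ in $N[n]$ gives $S^4$ for both framings.
\end{lem}

\begin{proof}
The quotient of $V$ by $\iota$ is a ball, with branch set a trivial $2$-string tangle. So $\iota$ is the covering involution of $L_n$ as the double branched cover of a $2$-bridge link. This link is a knot, since $n$ is odd. By Zeeman's theorem~\cite{Zeeman}, the exterior of the $2$-twist spin of a knot is the mapping torus of the covering involution on the double branched cover, punctured at a fixed point. Hence the exterior of $z$ in $N[n]$ is the exterior of a twist-spun knot in $S^4$. The two surgeries on $z$ are therefore $S^4$ and the Gluck twist on this knot. Gordon proved that the Gluck twist on any twist-spun knot is diffeomorphic to $S^4$~\cite{Gordon}.
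\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:klein}]
We fix manifolds
\[
W'=N\langle x\mid tx^2t^{-1}=x^3\rangle\quad\text{and}\quad E'=W'_{z,\eta},\quad\text{where }\eta=[x,txt^{-1}].
\]

We first show that $E'[n]\cong S^4$ for every odd $n\geq1$. In $\pi_1(W'[n])$ we have $t^n=1$, and so
\[
x^{2^n}=t^nx^{2^n}t^{-n}=x^{3^n}.
\]
Thus $x$ has odd order, and is a power of $x^2$. It follows that $txt^{-1}$ is a power of $x$, so $\eta=1$. By Lemma~\ref{lem:collapse}, $E'[n]$ is a manifold
\[
N[n]\langle x\mid tx^2t^{-1}x^{-3},\ z\rangle .
\]
Modulo $z$ we have $t^2=t^n=1$, so $t=1$ and the first relator equals $x^{-1}$. We slide, cancel $x$, and apply Lemma~\ref{lem:twistspin}. Hence the $K_n$ are Klein bottles in $S^4$ with exterior $E'$.

To distinguish them, note that $\pi_1(W')$ is the amalgamated product of $\pi_1(N)$ and $H=\langle t,x\mid tx^2t^{-1}=x^3\rangle$ along the infinite cyclic group $\langle t\rangle$. The group $H$ is torsion-free, and
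\[
\eta=x\,t\,x\,t^{-1}x^{-1}t\,x^{-1}t^{-1}
\]
is non-trivial in $H$ by Britton's lemma~\cite[Section IV.2]{LS}. Suppose that $z^p\eta^q=1$ in $\pi_1(W')$. The homomorphism to $\Z$ with $z\mapsto1$ and $t,x\mapsto0$ shows that $p=0$, and then $q=0$ as well. By Lemma~\ref{lem:embed}, $\pi_1(W')$ injects into $\pi_1(E')$.

So the peripheral subgroup of $K_n$ is $\langle t,z\mid ztz^{-1}=t^{-1}\rangle$, and its meridian is $t^n$. The quotient of the peripheral subgroup by the meridian is $\Z/n\rtimes\Z$, which has exactly $n$ elements of finite order. By Lemma~\ref{lem:peripheral}, this number is an invariant of the homeomorphism type of $(S^4,K_n)$.
\end{proof}

For completeness we include the standard argument which handles the surfaces not discussed so far.

\begin{prop}\label{prop:rigid}
Let $F$ be a surface knot which has negative Euler characteristic, or is a Klein bottle with non-zero normal Euler number. Then $F$ is determined by its exterior.
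\end{prop}

\begin{proof}
The circle bundle $\partial E(F)$ is Haken, and it is not covered by $S^3$, $S^2\times\R$ or $T^3$. A diffeomorphism from such a manifold to another circle bundle is homotopic to a fiber-preserving one~\cite[\S3]{Scott}, and hence isotopic to it~\cite{Waldhausen}. Since $\mathrm{Diff}(S^1)\simeq O(2)$, we may make it linear on the fibers. So after an isotopy, any diffeomorphism $E(F)\to E(F')$ extends over the normal disk bundles, taking $F$ to $F'$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:list}]
Both numbers vanish exactly for tori and for Klein bottles with normal Euler number zero. These cases are covered by Theorems~\ref{thm:tori} and~\ref{thm:klein}; the $K_n$ have normal Euler number zero because $v=1$ defines a nowhere vanishing section of $N$. In all other cases at most two surface knots share an exterior, by~\cite{Gluck}, \cite{Price} and Proposition~\ref{prop:rigid}.
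\end{proof}

\section{Some open questions}\label{sec:questions}

The largest number of surface knots with a common exterior is now known for every type of surface but one.

\begin{ques}
Are there two inequivalent projective planes in $S^4$ with diffeomorphic exteriors?
\end{ques}

Our invariants can only see such a pair if the peripheral subgroup has more than two elements. The first projective plane with this property was found recently in~\cite{HKMN}.

Our tori are distinguished by fundamental groups, which leaves room for a purely smooth phenomenon.

\begin{ques}
Can infinitely many inequivalent tori in $S^4$ be topologically isotopic and have diffeomorphic exteriors?
\end{ques}

Finally, the curve $s$ is null-homotopic in all of our torus exteriors. In contrast, the boundary of a non-trivial knot exterior in $S^3$ is incompressible.

\begin{ques}
Suppose that $\pi_1(\partial E(T))\to\pi_1(E(T))$ is injective. Is the torus $T$ determined by its exterior, at least up to finite ambiguity?
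\end{ques}

\appendix

\section{Fundamental groups of conditional surgeries}\label{app}

Here we prove Theorem~\ref{thm:groups}. We use the following facts about an amalgamated product~\cite[Section IV.2]{LS}. The factors inject. A non-empty product of elements taken alternately from the two factors, none of them in the amalgamated subgroup, is non-trivial. Every element of finite order is conjugate into a factor.

\subsection{An embedding lemma}

For elements $\gamma,\eta$ of a group $B$, let $B_{\gamma,\eta}$ be the group obtained from $B$ by adding the three generators and four relations of Definition~\ref{def:conditional}. Thus $\pi_1(X_{\gamma,\eta})=\pi_1(X)_{\gamma,\eta}$, and for $r\in B$ we have
\begin{equation}\label{eq:quotient}
B_{\gamma,\eta}/\nc{r}=\big(B/\nc{r}\big)_{\gamma,\eta}.
\end{equation}
We call $\gamma$ and $\eta$ \emph{independent} if $\gamma^p\eta^q=1$ holds only for $p=q=0$. Elements with independent images under some homomorphism are themselves independent.

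\begin{lem}\label{lem:embed}
If $\gamma$ and $\eta$ are independent, then $B$ injects into $B_{\gamma,\eta}$, and every element of finite order in $B_{\gamma,\eta}$ is conjugate into $B$.
\end{lem}

\begin{proof}
The trefoil group $C=\langle a,b\mid aba=bab\rangle$ is torsion-free, and has the representation
\[
a\mapsto\begin{pmatrix}1&1\\0&1\end{pmatrix},\qquad b\mapsto\begin{pmatrix}1&0\\-1&1\end{pmatrix}.
\]
We read off two facts.
\begin{enumerate}
\item[(i)] Neither $b$ nor $b^{-1}a^pb$ with $p\neq0$ lies in $\langle a\rangle$. Indeed, their lower left entries are $-1$ and $-p$.
\item[(ii)] The elements $a$ and $b^4$ freely generate a free group. Indeed, conjugation by $\mathrm{diag}(2,1)$ takes their images to $\left(\begin{smallmatrix}1&2\\0&1\end{smallmatrix}\right)$ and $\left(\begin{smallmatrix}1&0\\-2&1\end{smallmatrix}\right)$, the classical ping-pong pair.
\end{enumerate}

Let $B'$ be obtained from $B$ by adding $h$ and the relation $\gamma h\gamma=h\gamma h$. As $\gamma$ has infinite order, $B'$ is the amalgamated product along $\langle\gamma\rangle$ of $B$ and a copy of $C$, in which $\gamma,h$ play the roles of $a,b$.

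We claim that $\gamma$ and $h\eta h^{-1}$ freely generate a free subgroup of $B'$. A non-empty reduced word in these two elements is either a non-zero power of $\gamma$, or has the form
\[
(\gamma^{p_0}h)\,\eta^{q_1}\,(h^{-1}\gamma^{p_1}h)\,\eta^{q_2}\cdots\eta^{q_n}\,(h^{-1}\gamma^{p_n}),
\]
where $n\geq1$ and $q_1,\ldots,q_n,p_1,\ldots,p_{n-1}$ are non-zero. The terms in parentheses lie outside $\langle\gamma\rangle$ by (i), and the powers of $\eta$ do so by independence. So the word is non-trivial, which proves the claim.

By the claim and (ii), the relations $a=h\eta h^{-1}$ and $b^4=\gamma$ exhibit $B_{\gamma,\eta}$ as an amalgamated product of $B'$ and $C$ along a free group of rank two. Both statements follow, since $C$ is torsion-free.
\end{proof}

\subsection{The test curves}

From now on let
\[
B=\pi_1(W)=\langle\mu,\lambda,x,y\mid[\mu,\lambda]=1,\ \mu x\mu^{-1}=x^2,\ y^2=\lambda\rangle,
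\]
so that $G=B_{y,\eta_k}$. We write $B_j=B/\nc{m_j^3}$.

We will use one particular quotient of $B_0$. Let $M$ be the free product of the groups $\langle x_n\mid x_n^7\rangle$ for $n\in\Z$. Let $\langle\mu\mid\mu^3\rangle\times\langle y\rangle$ act on $M$ by $\mu x_n\mu^{-1}=x_n^2$ and $yx_ny^{-1}=x_{n+1}$. This is an action because $2^3\equiv1\pmod 7$. Sending $x$ to $x_0$ and $\lambda$ to $y^2$ defines a homomorphism
\[
\psi\colon B_0\to M\rtimes(\Z/3\times\Z).
\]

\begin{lem}\label{lem:independent}
The elements $y$ and $\eta_k$ are independent in $B_j$ for every $j\in\Z$, and in $B/\nc{m_j}$ for every $j\notin J_k$.
\end{lem}

\begin{proof}
First let $k=\infty$, so that only $B_j$ has to be considered. Suppose that $y^p\eta_\infty^q=1$. Killing $x$ and $\lambda$ maps $B_j$ onto $\langle\mu\mid\mu^3\rangle*\langle y\mid y^2\rangle$. There $[\mu,y]$ has infinite order and $y$ has finite order, so $q=0$. The homomorphism $B_j\to\Z$ which sends $(\mu,\lambda,x,y)$ to $(-2j,2,0,1)$ then gives $p=0$.

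Now let $k$ be finite, and put
\[
f_k(Y)=(1-Y^2)\prod_{i=1}^{k-1}(1-2Y^{2i}).
\]
For any $Y\in\C\setminus\{0\}$ the group $B$ acts on $\C$ by
\[
x(\zeta)=\zeta+1,\qquad\mu(\zeta)=2\zeta,\qquad y(\zeta)=Y\zeta,\qquad\lambda(\zeta)=Y^2\zeta .
\]
Here $m_i$ is multiplication by $2Y^{2i}$. The commutator of translation by $c$ with multiplication by $d$ is translation by $c(1-d)$. So $\eta_k$ is translation by $f_k(Y)$. If $|Y|\neq1$ and $f_k(Y)\neq0$, the images of $y$ and $\eta_k$ are therefore independent.

Suppose that $j\neq0$. Given a cube root of unity $\omega$, choose $Y$ with $2Y^{2j}=\omega$. Then $|Y|\neq1$, and $|2Y^{2i}|=2^{1-i/j}\neq1$ for $i\neq j$. So the only factor of $f_k(Y)$ that can vanish is the one with $i=j$, which equals $1-\omega$. For $\omega\neq1$ this factor is non-zero, and the action descends to $B_j$. For $\omega=1$ and $j\notin J_k$ this factor does not occur, and the action descends to $B/\nc{m_j}$.

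Since $0\in J_k$, only $B_0$ remains. Identify the abelianization of $M$ with $\F_7[Y^{\pm1}]$ by sending $x_n$ to $Y^n$. Then $\mu$ acts by $2$ and $y$ by $Y$. By the same computation as above, $\psi(\eta_k)$ is an element of $M$ with class $f_k(Y)$. Modulo $7$ this polynomial has constant term $1$ and positive degree, so it has at least two non-zero terms. An element of finite order in $M$ is conjugate to a power of some $x_n$, so its class has at most one. Hence $\psi(\eta_k)$ has infinite order. As $\psi(y)$ has infinite order modulo $M$, the two elements are independent.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:groups}}

\begin{proof}[Proof of Theorem~\ref{thm:groups}]
(1) By Lemma~\ref{lem:independent}, $y$ and $\eta_k$ are independent in $B$. So $B$ injects into $G$ by Lemma~\ref{lem:embed}, and $\lambda=y^2$ has infinite order in $G$. Since $\mu$ generates $H_1(G)\cong\Z$ and $\lambda$ is null-homologous, these two commuting elements generate $\Z^2$.

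(2) By~\eqref{eq:quotient} and Lemmas~\ref{lem:embed} and~\ref{lem:independent}, $G/\nc{m_j^3}$ has an element of order $7$ if and only if $B_j$ does. In $B_0$ we have $x=\mu^3x\mu^{-3}=x^8$ and $\psi(x)\neq1$, so $x$ has order $7$.

Let $j\neq0$. Then both $\mu$ and $\lambda$ have infinite order in
\[
A_j=\langle\mu,\lambda\mid[\mu,\lambda],\ m_j^3\rangle\cong\Z/3\times\Z .
\]
Hence $B_j$ is the iterated amalgamated product
\[
\langle y\rangle *_{\langle\lambda\rangle}A_j*_{\langle\mu\rangle}\langle\mu,x\mid\mu x\mu^{-1}=x^2\rangle .
\]
The outer factors are $\Z$ and $\Z[\tfrac12]\rtimes\Z$, which are torsion-free. So every non-trivial element of finite order in $B_j$ is conjugate into $A_j$, and has order $3$.

(3) Let $j\notin J_k$. By~\eqref{eq:quotient} and Lemmas~\ref{lem:embed} and~\ref{lem:independent}, the element $y$ has infinite order in $G/\nc{m_j}$.
\end{proof}

\begin{thebibliography}{HKMN26}

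\bibitem[AC65]{AC} J.~J. Andrews and M.~L. Curtis, \emph{Free groups and handlebodies}, Proc. Amer. Math. Soc. \textbf{16} (1965), 192--195.

\bibitem[AT17]{AT} T.~Abe and M.~Tange, \emph{Ribbon disks with the same exterior}, 2017, arXiv:1703.04913.

\bibitem[BS62]{BS} G.~Baumslag and D.~Solitar, \emph{Some two-generator one-relator non-Hopfian groups}, Bull. Amer. Math. Soc. \textbf{68} (1962), 199--201.

\bibitem[CS76]{CS} S.~E. Cappell and J.~L. Shaneson, \emph{There exist inequivalent knots with the same complement}, Ann. of Math. \textbf{103} (1976), 349--353.

\bibitem[GL89]{GL} C.~McA. Gordon and J.~Luecke, \emph{Knots are determined by their complements}, J. Amer. Math. Soc. \textbf{2} (1989), 371--415.

\bibitem[Glu62]{Gluck} H.~Gluck, \emph{The embedding of two-spheres in the four-sphere}, Trans. Amer. Math. Soc. \textbf{104} (1962), 308--333.

\bibitem[Gor76]{Gordon} C.~McA. Gordon, \emph{Knots in the $4$-sphere}, Comment. Math. Helv. \textbf{51} (1976), 585--596.

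\bibitem[HKMN26]{HKMN} M.~Hughes, S.~Kim, M.~Miller, and G.~Nahm, \emph{An irreducible real projective plane in the $4$-sphere}, 2026, arXiv:2605.12921.

\bibitem[Iwa88]{Iwase} Z.~Iwase, \emph{Dehn-surgery along a torus $T^2$-knot}, Pacific J. Math. \textbf{133} (1988), 289--299.

\bibitem[KK94]{KK} T.~Kanenobu and K.~Kazama, \emph{The peripheral subgroup and the second homology of the group of a knotted torus in $S^4$}, Osaka J. Math. \textbf{31} (1994), 907--921.

\bibitem[KP25]{KP} M.~Kegel and L.~Piccirillo, \emph{Knots that share four surgeries}, 2025, arXiv:2505.13168.

\bibitem[Kuh25]{Kuhrman} J.~Kuhrman, \emph{More exotic $\mathbb{RP}^2$-knots and homotopy spheres}, 2025, arXiv:2507.03798.

\bibitem[Lar18]{Larson} K.~Larson, \emph{Surgery on tori in the $4$-sphere}, Math. Proc. Cambridge Philos. Soc. \textbf{164} (2018), 109--124.

\bibitem[Lit81]{Litherland} R.~A. Litherland, \emph{The second homology of the group of a knotted surface}, Quart. J. Math. Oxford \textbf{32} (1981), 425--434.

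\bibitem[LS77]{LS} R.~C. Lyndon and P.~E. Schupp, \emph{Combinatorial group theory}, Springer, 1977.

\bibitem[Mon83]{Montesinos} J.~M. Montesinos, \emph{On twins in the four-sphere I}, Quart. J. Math. Oxford \textbf{34} (1983), 171--199.

\bibitem[Pri77]{Price} T.~M. Price, \emph{Homeomorphisms of quaternion space and projective planes in four space}, J. Austral. Math. Soc. Ser. A \textbf{23} (1977), 112--128.

\bibitem[Rab58]{Rabin} M.~O. Rabin, \emph{Recursive unsolvability of group theoretic problems}, Ann. of Math. \textbf{67} (1958), 172--194.

\bibitem[Sco83]{Scott} P.~Scott, \emph{The geometries of $3$-manifolds}, Bull. London Math. Soc. \textbf{15} (1983), 401--487.

\bibitem[Suc85]{Suciu} A.~I. Suciu, \emph{Infinitely many ribbon knots with the same fundamental group}, Math. Proc. Cambridge Philos. Soc. \textbf{98} (1985), 481--492.

\bibitem[Wal68]{Waldhausen} F.~Waldhausen, \emph{On irreducible $3$-manifolds which are sufficiently large}, Ann. of Math. \textbf{87} (1968), 56--88.

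\bibitem[Zee65]{Zeeman} E.~C. Zeeman, \emph{Twisting spun knots}, Trans. Amer. Math. Soc. \textbf{115} (1965), 471--495.

\end{thebibliography}

\end{document}
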